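\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\rad}{rad}

\title{Behrend-type bounds for polynomial progressions of distinct degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P,Q\in\ZZ[y]$ have distinct degrees and zero constant terms, and suppose that one of them has a nonzero linear term. We prove that a subset of $\{1,\dots,N\}$ containing no progression $x,x+P(y),x+Q(y)$ with $y\neq0$ has size $O(N\exp(-(\log N)^c))$. For generic pairs, such as $y$ and $2y+y^2$, we construct such sets of size $N\exp(-O(\sqrt{\log N}))$. The upper bound therefore has the correct shape, and the integer counterpart of the polynomial Szemer\'edi theorem for sets of large Hausdorff dimension is false. For distinct-degree progressions of any length, we show that quasipolynomial counting bounds are equivalent to a statement modulo powers of a few primes, and that in general they imply quasipolynomial bounds in Szemer\'edi's theorem.
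\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polynomial progressions in sparse sets}
Let $\cP=\{P_1,\dots,P_k\}\subset\ZZ[y]$ consist of nonzero polynomials with zero constant terms. Write $r_\cP(N)$ for the largest size of a subset of $[N]=\{1,\dots,N\}$ containing no progression
\begin{equation}\label{pattern}
x,\ x+P_1(y),\ \dots,\ x+P_k(y)
\end{equation}
with $y\ne0$. Bergelson and Leibman \cite{BL} proved that $r_\cP(N)=o(N)$. When the degrees are distinct, very sparse sets are known to contain \eqref{pattern} in other settings. Peluse \cite{P19} showed that density $p^{-\epsilon}$ suffices in $\FF_p$, and Hong \cite{Hong} showed that Hausdorff dimension larger than $1-\epsilon$ suffices on the torus. The corresponding statement in the integers would be a power saving $r_\cP(N)\lesssim N^{1-\epsilon}$.

For $k=1$ this has recently been obtained in \cite{OAI1,OAI2}, following the bound $N\exp(-c\sqrt{\log N})$ of Green and Sawhney \cite{GS} for square differences. For $k\ge2$ the known bounds are far apart. Peluse \cite{P20} gave the first upper bound for all families with distinct degrees. Peluse and Prendiville \cite{PP} reached $N(\log N)^{-c}$ for $x,x+y,x+y^2$, and Shao and Wang \cite{SW} did so for all distinct degrees; see also \cite{KMTT,Zhao}. The lower bounds that we know of, due to Ruzsa \cite{Ruz} and Younis \cite{You}, have the form $N^{1-c}$.

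Our first theorem determines the shape of $r_\cP(N)$ for a generic three-term progression with distinct degrees. It is neither logarithmic nor a power.

\begin{theorem}\label{Thm_Three}
Let $\cP=\{P,Q\}$, where $P,Q\in\ZZ[y]$ are nonzero polynomials with distinct degrees and zero constant terms, and $(P'(0),Q'(0))\neq(0,0)$. There is $c=c(\cP)>0$ such that
\[
r_{\cP}(N)\lesssim_\cP N\exp\big(-(\log N)^{c}\big).
\]
If, in addition, $0,P'(0),Q'(0)$ are distinct and $0$ is the only common complex root of $P$ and $Q$, then there is $C=C(\cP)$ such that
\[
r_{\cP}(N)\gtrsim_\cP N\exp\big(-C\sqrt{\log N}\big).
\]
\end{theorem}

Both bounds apply to $x,x+y,x+2y+y^2$. The upper bound implies that every set of positive integers with divergent reciprocal sum contains the progression. In particular, so does every subset of the primes of positive relative density.

The contrast with \cite{Hong} has a simple source. On the torus one may take $y$ large, so that the leading terms govern the progression. A set of integers can force $y$ to be $p$-adically small. The linear terms then take over, and the progression imitates an arithmetic one.

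\subsection{A local-to-global principle}
The main part of the proof works for progressions of every length, and shows that this $p$-adic effect is the only obstacle to quasipolynomial bounds. Put $\cL(\alpha)=\log(10/\alpha)$ and $P_0=0$, and let $\rad(W)$ be the product of the primes dividing $W$.

\begin{theorem}\label{Thm_LocalGlobal}
Let $P_1,\dots,P_k\in\ZZ[y]$ have zero constant terms and degrees $1\le d_1<\dots<d_k=d$. The following statements are equivalent.
\begin{enumerate}
\item[(G)] There is $C$ such that, whenever $0<\alpha\le1$, $N\ge\exp(\cL(\alpha)^C)$ and $A\subset[N]$ has $|A|\ge\alpha N$, the progression \eqref{pattern} lies in $A$ for at least $\exp(-\cL(\alpha)^C)N^{1+1/d}$ pairs $(x,y)\in\ZZ\times\NN$.
\item[(L)] There is $C$ such that, whenever $0<\beta\le 1$, $W\in\NN$ and $G\subset\ZZ/W\ZZ$ has $|G|\ge\beta W$,
\[
\EE_{z,w\in\ZZ/W\ZZ}\prod_{i=0}^k1_G(z+P_i(w))\ge\exp\big(-\cL(\beta/\rad(W))^C\big).
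\]
\end{enumerate}
\end{theorem}

The point of (L) is that it tolerates a loss for every prime dividing $W$, so it can be proved by analysis in $\ZZ_p$.

The proof of Theorem \ref{Thm_LocalGlobal} starts from the multilinear Weyl inequality of Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. Hong \cite{Hong} passes from a smoothing inequality for bounded functions to a count for Frostman measures by bounding Littlewood--Paley pieces. We make the same passage for an arithmetic Frostman condition, with pieces sorted by denominator. The necessary bounds come from global hypercontractivity \cite{KLLM,KLM}, which Green and Sawhney \cite{GS} introduced to this subject. We do not iterate a density increment, since each iteration would replace $N$ by a small power of $N$. Instead we cut $A$ once into Frostman pieces with a common modulus, and use the fact that the relevant bounds survive when pieces are merged. The size of $y$ is chosen by pigeonholing over scales as in Bourgain \cite{Bou}, with entropy in place of energy as in Tao \cite{Tao}.

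For three-term progressions we prove (L) by means of a $p$-adic Sobolev smoothing inequality that is uniform as $y\to0$. The linear relation among the three points is not the only approximate resonance, so an exponential change of variables is needed to find the right threshold. Above this threshold we use local Fourier expansions and a sublevel set estimate, in the manner of Joly, M\'etivier and Rauch \cite{JMR} and Christ \cite{Chr}. Below it we use the Kelley--Meka theorem \cite{KM}, in the stronger form for corners \cite{JLLOS}.

\subsection{Longer progressions and Szemer\'edi's theorem}
The lower bound in Theorem \ref{Thm_Three} is a special case of the next result. Let $r_{k+1}(N)$ be the largest size of a subset of $[N]$ with no nontrivial arithmetic progression of length $k+1$.

\begin{theorem}\label{Thm_Lower}
Suppose that the greatest common divisor of $P_1,\dots,P_k$ in $\QQ[y]$ is $y$.
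\begin{enumerate}
\item[(a)] If $0,P_1'(0),\dots,P_k'(0)$ take at least three distinct values, then $r_\cP(N)\gtrsim_\cP N\exp(-C\sqrt{\log N})$ for some $C=C(\cP)$.
\item[(b)] If $\cP=\{y,\,2y+y^2,\,\dots,\,ky+y^k\}$, then there is $C=C(k)$ such that, for large $N$,
\[
\frac{r_\cP(N)}N\ge\Big(\frac{r_{k+1}(N)}{CN}\Big)^{C\log\log N}.
\]
\end{enumerate}
\end{theorem}

Thus a quasipolynomial bound for all progressions with distinct degrees would imply the quasipolynomial Szemer\'edi theorem, which was obtained only very recently \cite{OAI3}. The construction places Behrend's sets \cite{Beh} in blocks of digits of doubling length. The use of digits goes back to Ruzsa \cite{Ruz}.

We do not prove (L) for $k\ge3$, so for longer progressions we obtain the equivalence and the lower bounds, but no unconditional upper bound. We also leave open the case $P'(0)=Q'(0)=0$, and the question of a power saving for progressions such as $x,x+y,x+y^2$, to which the lower bound does not apply.

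\subsection{Organization of the paper}
Section \ref{Sec_Prelim} collects notation, the two deep theorems that we quote, and some elementary lemmas. Theorem \ref{Thm_LocalGlobal} is proved in Section \ref{Sec_Global}. Section \ref{Sec_Local} contains the $p$-adic smoothing inequality and the upper bound in Theorem \ref{Thm_Three}. Theorem \ref{Thm_Lower} is proved in Section \ref{Sec_Lower}.

\section{Notation and preliminaries}\label{Sec_Prelim}

\subsection{Notation and conventions}
The constants $c,C$, and those implicit in $\lesssim$ and $O(\cdot)$, may depend on $\cP$ and on the constant in (L), but on nothing else. We write $e(\theta)=e^{2\pi i\theta}$, and $\EE$ denotes an average. For a finite set $S$ of primes, $\ZZ_S=\prod_{p\in S}\ZZ_p$ carries its Haar probability measure.

A periodic function $f$ on $\ZZ$ is a finite combination of characters $e(\theta n)$ with $\theta\in\QQ/\ZZ$, and we call these $\theta$ its \emph{frequencies}. The norm $\|f\|_s$ is taken with respect to the average over a period. For periodic $f_0,\dots,f_k$ we define the counting operators
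\[
\Lambda_M(f_0,\dots,f_k)=\EE_x\,\EE_{y\in[M]}\prod_{i=0}^kf_i(x+P_i(y)),\qquad \Lambda_\infty=\lim_{M\to\infty}\Lambda_M,
\]
where $x$ runs over a common period.

\subsection{The multilinear Weyl inequality}
For $M,R\ge1$, let $\fM_j(R,M)$ be the set of $\xi\in\RR/\ZZ$ within distance $RM^{-d_j}$ of a fraction with denominator at most $R$. The following is a special case of \cite[Theorem 6.1]{KMPWW}.

\begin{theorem}\label{Thm_Weyl}
Let $P_1,\dots,P_k\in\ZZ[y]$ have degrees $1\le d_1<\dots<d_k$. There is $\sigma\in(0,1)$ with the following property. Let $M,R\ge1$ and $F_1,\dots,F_k\in\ell^2(\ZZ^k)$. Suppose that, for some $j$, the Fourier transform of $F_j$ in the $j$-th variable vanishes on $\fM_j(R,M)$. Then
\[
\Big\|\EE_{y\in[M]}\prod_{i=1}^kF_i(\,\cdot+P_i(y)e_i)\Big\|_{\ell^{(k+1)/k}(\ZZ^k)}\lesssim(R^{-\sigma}+M^{-\sigma})\prod_{i=1}^k\|F_i\|_{\ell^{k+1}(\ZZ^k)}.
\]
\end{theorem}

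\begin{corollary}\label{Cor_Weyl}
Let $f_0,\dots,f_k$ be periodic functions on $\ZZ$, and let $1\le j\le k$.
\begin{enumerate}
\item[(a)] If $f_j$ has no frequency in $\fM_j(R,M)$, then
\[
|\Lambda_M(f_0,\dots,f_k)|\lesssim(R^{-\sigma}+M^{-\sigma})\prod_{i=0}^k\|f_i\|_{k+1}.
\]
\item[(b)] If every frequency of $f_j$ has denominator larger than $R$, then
\[
|\Lambda_\infty(f_0,\dots,f_k)|\lesssim R^{-\sigma}\prod_{i=0}^k\|f_i\|_{k+1}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Take a Schwartz function $\chi\ge0$ on $\RR^k$ with $\int\chi^{k+1}=1$ and $\widehat\chi$ compactly supported. Put $F_i(\mathbf x)=f_i(x_1+\dots+x_k)\chi(\mathbf x/K)$. Since $\fM_j(R,M)$ is closed, Theorem \ref{Thm_Weyl} applies for large $K$. Pair the average with $F_0$, divide by $K^k$, and let $K\to\infty$ to get (a). Letting $M\to\infty$ gives (b).
\end{proof}

\subsection{Linear three-point patterns}
A \emph{corner} is a triple $(i,j),(i+n,j),(i,j+n)$ with $n\ne0$. We quote the theorem of Jaber, Liu, Lovett, Ostuni and Sawhney \cite{JLLOS}.

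\begin{theorem}\label{Thm_Corners}
There is an absolute constant $c>0$ such that every subset of $[K]^2$ with no corner has size $O(K^2\exp(-(\log K)^c))$.
\end{theorem}

Varnavides' averaging argument turns this into a count.

\begin{lemma}\label{Lma_Linear}
If $a,b\in\ZZ$ and $G\subset\ZZ_S$ has measure at least $\beta$, then
\[
\iint_{\ZZ_S^2}1_G(s)1_G(s+av)1_G(s+bv)\,ds\,dv\ge\exp(-\cL(\beta)^{C}).
\]
\end{lemma}

\begin{proof}
Choose $K\le\exp(\cL(\beta)^{O(1)})$ so that every subset of $[K]^2$ of density at least $\beta/2$ contains a corner. For random $s,v$, the set $\{(i,j)\in[K]^2:s+(ai+bj)v\in G\}$ has mean density at least $\beta$. Hence it contains a corner with probability at least $\beta/2$. There are at most $2K^3$ corners. So for some $0<|n|\le K$, the points $s,s+anv,s+bnv$ all lie in $G$ with probability at least $\beta/(4K^3)$. Finally, the law of $nv$ has density at most $K$.
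\end{proof}

\subsection{Entropy increments}

\begin{lemma}\label{Lma_Entropy}
If $(b^t)$ is a martingale with values in $[0,2]$ and mean $\beta>0$, then
\[
\sum_t\|b^{t+1}-b^t\|_1^2\le2\beta^2\log(2/\beta).
\]
\end{lemma}

\begin{proof}
The numbers $\mathcal E_t=\EE\,b^t\log b^t$ lie in $[\beta\log\beta,\beta\log2]$. The relative entropy of the density $b^{t+1}/\beta$ with respect to $b^t/\beta$ is $(\mathcal E_{t+1}-\mathcal E_t)/\beta$. Apply Pinsker's inequality and sum over $t$.
\end{proof}

\subsection{Global hypercontractivity}
Consider a finite product $\Omega_1\times\dots\times\Omega_n$ of finite probability spaces. Let $E_j$ be the average in the $j$-th coordinate. Put $L_j=I-E_j$, $L_U=\prod_{j\in U}L_j$ and $T_\rho=\prod_j(E_j+\rho L_j)$. The next lemma is a weak form of the inequalities in \cite{KLLM,KLM}, and we include the short proof.

\begin{lemma}\label{Lma_Hyper}
Let $\ell\ge2$ be even and $\rho=1/(2\ell)$. Every function $F$ with values in a real Hilbert space satisfies
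\[
\|T_\rho F\|_\ell^\ell\le\sum_{U\subset[n]}\EE_{z_U}\|L_UF(z_U,\cdot)\|_2^\ell,
\]
where the inner norm is taken in the coordinates outside $U$.
\end{lemma}

\begin{proof}
Taylor's formula gives
\[
|a+b|^\ell\le|a|^\ell+\ell|a|^{\ell-2}\langle a,b\rangle+\tfrac{\ell^2}2(|a|+|b|)^{\ell-2}|b|^2.
\]
Distinguishing whether $|b|\le|a|/\ell$, we have $(|a|+|b|)^{\ell-2}\le3|a|^{\ell-2}+(2\ell|b|)^{\ell-2}$. For $n=1$, take $a=E_1F$ and $b=\rho L_1F$, and average. The linear term vanishes, so
\[
\|T_\rho F\|_\ell^\ell\le|a|^\ell+\tfrac38|a|^{\ell-2}\|L_1F\|_2^2+\tfrac18\|L_1F\|_\ell^\ell\le\|F\|_2^\ell+\|L_1F\|_\ell^\ell.
\]
For general $n$, let $T'$ be the operator $T_\rho$ in the first $n-1$ coordinates. The case $n=1$ gives, pointwise in those coordinates,
\[
\EE_{z_n}|T_\rho F|^\ell\le(\EE_{z_n}|T'F|^2)^{\ell/2}+\EE_{z_n}|T'L_nF|^\ell.
\]
In the first term, regard $F$ as a function of $n-1$ coordinates with values in a Hilbert space of functions on $\Omega_n$. The induction hypothesis then yields the sets $U\not\ni n$. In the second term, applied for each fixed $z_n$, it yields the sets $U\ni n$.
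\end{proof}

\section{Proof of Theorem \ref{Thm_LocalGlobal}}\label{Sec_Global}

One direction is immediate. Assume (G), and let $A$ be the set of $n\in[N]$ whose residue lies in $G$. A progression in $[N]$ has $|y|\lesssim N^{1/d}$. As $N\to\infty$, the number of progressions in $A$ is therefore at most a constant times $N^{1+1/d}$ times the average in (L). This gives (L).

The rest of the section proves that (L) implies (G). We fix
\[
\epsilon=\frac{\sigma}{8k},\qquad\text{an even integer }\ell\ge k+1,\qquad B=(50\ell)^{1/\epsilon}.
\]

\subsection{Spread measures}
For a finitely supported $\nu:\ZZ\to[0,\infty)$, put $\widehat\nu(\theta)=\sum_n\nu(n)e(-\theta n)$ and
\[
\nu_r(n)=\sum_{b\in(\ZZ/r\ZZ)^\times}\widehat\nu(b/r)e(bn/r).
\]
The functions $\nu_r$ are real and mutually orthogonal. They play the role of Littlewood--Paley pieces, and the following is our Frostman condition.

\begin{definition}
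Let $m$ be divisible by every prime $p\le B$, and let $D\ge1$. We call $\nu$ \emph{$(m,D)$-spread} if the following hold.
\begin{enumerate}
\item[(i)] $\nu$ is supported on $I\cap(a+m\ZZ)$ for some $a$ and some interval $I$ with $|I|\ge mD^{3\ell}$, and $\nu(n)\le e^\ell m/|I|$ for all $n$.
\item[(ii)] $\nu(b+r\ZZ)\le r^{\epsilon-1}$ for all $b$ and all $r\le D$ coprime to $m$.
\end{enumerate}
\end{definition}

Taking $r=1$ shows that the total mass is at most $1$. The definition is hereditary: if $s\le D$ is coprime to $m$, then
\begin{equation}\label{hereditary}
s^{1-\epsilon}\,\nu1_{z+s\ZZ}\quad\text{is $(ms,D/s)$-spread for every $z$.}
\end{equation}

Let $\nu$ be any measure of mass at most $1$, and let $F=\sum_{r\in\cR}\nu_r$, where $\cR$ is a set of integers $r\le D$ coprime to $m$. Then $F^\ell$ is a combination of characters of period at most $D^\ell$, coprime to $m$, whose coefficients have absolute sum at most $D^{2\ell}$. Summing each character over a progression gives
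\begin{equation}\label{moment}
\frac m{|I|}\sum_{n\in I\cap(a+m\ZZ)}F(n)^\ell\le\|F\|_\ell^\ell+1\qquad\text{whenever }|I|\ge mD^{3\ell}.
\end{equation}

The next proposition is a version of the arithmetic level-$d$ inequality of \cite{GS}, and its proof follows the same induction.

\begin{proposition}\label{Prop_Level}
If $\nu$ is $(m,D)$-spread and $\cR$ is a set of integers $r\le D$ coprime to $m$, then $\|\sum_{r\in\cR}\nu_r\|_\ell\le D^{2\epsilon}$.
\end{proposition}

\begin{proof}
We prove this together with the bound
\[
E(\nu,D):=\sum_{r\le D,\ (r,m)=1}\|\nu_r\|_2^2\le D^{2\epsilon},
\]
by induction on the integer part of $\Omega=\log D/\log B$. If $D<B$, only $r=1$ occurs and both bounds are trivial. Suppose that $\Omega\ge1$. Every $r$ that occurs has at most $\Omega$ prime factors, counted with multiplicity. Put $X=\max(E(\nu,D)^{1/2},D^\epsilon)$ and $F=\sum_{r\in\cR}\nu_r$.

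By the Chinese remainder theorem, $F$ is a function on a product of groups $\ZZ/p^j\ZZ$. Here $L_p\nu_r$ equals $\nu_r$ if $p\mid r$, and vanishes otherwise. So $F=T_\rho F^*$, where $\rho=1/(2\ell)$, $F^*=\sum_{r\in\cR}(2\ell)^{\omega(r)}\nu_r$, and $\omega(r)$ counts distinct prime factors. Write $Y_U(z_U)=\|L_UF^*(z_U,\cdot)\|_2$. By orthogonality,
\[
\sum_U\EE\,Y_U^2\le(8\ell^2)^\Omega X^2,\qquad Y_\emptyset\le(2\ell)^\Omega X.
\]

Now let $U\neq\emptyset$, and represent $z_U$ by an integer $z$. Every $r$ that contributes to $L_UF^*$ factors as $sr'$, where $U$ is the set of primes dividing $s$ and $(r',s)=1$. The formula for Ramanujan sums gives
\[
\nu_{sr'}(z_U,\cdot)=\sum_{s'\mid s}\mu(s/s')\,s'\,(\nu1_{z+s'\ZZ})_{r'},
\]
where $\mu$ is the M\"obius function. There are at most $2^\Omega$ choices of $s$, and for each of them at most $2^\Omega$ choices of $s'$ with $\mu(s/s')\ne0$. Fix $s$ and $s'$. Since $r'\le D/s<D/B$, the induction hypothesis and \eqref{hereditary} bound the $L^2$ norm of the weighted sum over $r'$ by
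\[
(2\ell)^\Omega(s')^{\epsilon}(D/s)^\epsilon\le(2\ell)^\Omega D^\epsilon.
\]
Thus $Y_U\le(8\ell)^\Omega X$ for every $U$, and Lemma \ref{Lma_Hyper} yields
\begin{equation}\label{selfbound}
\|F\|_\ell\le(8\ell)^\Omega X.
\end{equation}

Apply this with $\cR$ equal to the set of all $r\le D$ coprime to $m$. By H\"older's inequality, (i) and \eqref{moment},
\[
E(\nu,D)=\sum_n\nu(n)F(n)\le e\,(\|F\|_\ell^\ell+1)^{1/\ell}\le(50\ell)^\Omega X=D^\epsilon X.
\]
This forces $X=D^\epsilon$. For general $\cR$, \eqref{selfbound} now gives $\|F\|_\ell\le D^{2\epsilon}$.
\end{proof}

\subsection{Counting operators for spread measures}
Fix $R\ge1$ and an integer $W$ divisible by every prime $p\le B$. We call $\nu$ \emph{admissible} if it is a convex combination of $(W,R^k)$-spread probability measures. Put
\[
\nu^{\le D}=\sum_{r\le D,\ (r,W)=1}\nu_r.
\]
By Minkowski's inequality, admissible measures satisfy the conclusion of Proposition \ref{Prop_Level} with $m=W$, for every $1\le D\le R^k$.

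\begin{proposition}\label{Prop_Count}
If $\nu^0,\dots,\nu^k$ are admissible, then
\[
\Lambda_\infty\big((\nu^0)^{\le R^k},(\nu^1)^{\le R},\dots,(\nu^k)^{\le R}\big)=1+O(B^{-\sigma/2}).
\]
\end{proposition}

\begin{proof}
Let $\Lambda(D)$ be the left side with the last $k$ functions truncated at $\min(D,R)$. Then $\Lambda(B)=1$, since each of those functions equals $1$.

Let $D<R$ and $D'=\min(2D,R)$. The difference $\Lambda(2D)-\Lambda(D)$ is a sum of $k$ terms. In each term the last $k$ functions have denominators at most $D'$, and one of them has only denominators larger than $D$. The average in $x$ forces the $k+1$ frequencies to add up to zero, so the first function may be replaced by $(\nu^0)^{\le D'^k}$. Corollary \ref{Cor_Weyl}(b) and Proposition \ref{Prop_Level} bound each term by
\[
O(D^{-\sigma}D^{4k\epsilon})=O(D^{-\sigma/2}).
\]
Sum over $D=2^jB$.
\end{proof}

\subsection{Decomposition into spread pieces}
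Assume (L), and let $A$ be as in (G). After translating $A$ and changing $N$ and $\alpha$ by constant factors, we may assume that $N$ is a power of two, that $A\subset[N/4,3N/4)$, and that $L=\cL(\alpha)$ is large. Let $\ell$ be the least even integer with $\ell\ge L$, and put $\beta_0=(\alpha/4)^{1+1/\epsilon}$.

Let $\gamma$ be the lower bound that (L) provides for density at least $\beta_0/8$ and $\rad(W)\le4^B(4/\alpha)^{1/\epsilon}$. Define
\[
R=(\gamma\beta_0^{k+2})^{-4/\sigma},\qquad T=\lceil k\log_2R\rceil,\qquad W_*=(4^BR^{k+1})^T,
\]
and let $H$ be the least power of two exceeding $(W_*R)^{10k\ell}$. Then $H\le\exp(L^{O(1)})$. Taking $C$ large in (G), we may assume that $N\ge H^{C'L}$ for a constant $C'$ as large as we wish.

\begin{lemma}\label{Lma_Pieces}
There are $A^*\subset A$ with $|A^*|\ge\beta_0N$, and an integer $W\le W_*$, with the following properties.
\begin{enumerate}
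\item[(a)] $W=\rad(W)^T$, every prime $p\le B$ divides $W$, and $\rad(W)\le4^B(4/\alpha)^{1/\epsilon}$.
\item[(b)] Let $I$ be a dyadic interval of length at least $H$, and let $z\in\ZZ/W\ZZ$. If $A^*\cap I\cap(z+W\ZZ)$ is nonempty, then its uniform probability measure $\nu_{I,z}$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
For squarefree $u\le R^{k+1}$ with no prime factor $p\le B$, put $W_u=(u\prod_{p\le B}p)^T$. Then $W_u\le W_*$. A \emph{cell of type $u$} is a set $J=I\cap(a+W_u\ZZ)$, where $I$ is a dyadic interval of length $H$. Define the density of a set $A'$ in $J$ to be $W_u|A'\cap J|/H$, which is at most $2$. The \emph{score} of $J$ is this density times $u^{-\epsilon}$.

Fix $I$ and start with $A'=A\cap I$. As long as $|A'|\ge\alpha H/2$, choose a cell $J\subset I$ of maximal score, call $A'\cap J$ a \emph{piece}, and remove it from $A'$.

Some cell of type $1$ has score at least $\alpha/2$. Hence the chosen cell has density at least $\alpha/2$, and its type satisfies $u\le(4/\alpha)^{1/\epsilon}\le R$. Let $r\le R^k$ be coprime to $W_u$, and put $u'=u\rad(r)\le R^{k+1}$. Then $rW_u$ divides $W_{u'}$, so $J\cap(b+r\ZZ)$ is a union of $W_{u'}/(rW_u)$ cells of type $u'$. Comparing scores gives
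\[
|A'\cap J\cap(b+r\ZZ)|\le r^{\epsilon-1}|A'\cap J|.
\]
So the uniform probability measure on the piece is $(W_u,R^k)$-spread.

The pieces, over all $I$, contain at least $\alpha N/2$ points. Choose the type $u$ whose pieces contain the most points. Let $A^*$ be the union of these pieces, and put $W=W_u$. Then $|A^*|\ge\beta_0N$ and (a) holds. No cell is chosen twice, so every cell of type $u$ meets $A^*$ in one piece or not at all. This gives (b).
\end{proof}

\subsection{Choice of scale}
Let $\beta=|A^*|/N$, and identify $[0,N)$ with $\ZZ/N\ZZ$. For a power of two $h\in[H,N]$, let $I_h(x)$ be the dyadic interval of length $h$ containing $x$, and put
\[
b^{(h)}(x,z)=\frac Wh\,|A^*\cap I_h(x)\cap(z+W\ZZ)|,\qquad(x,z)\in\ZZ/N\ZZ\times\ZZ/W\ZZ.
\]
As $h$ decreases, these functions form a martingale with values in $[0,2]$ and mean $\beta$. The next lemma is the only place where (L) is used.

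\begin{lemma}\label{Lma_Scale}
There is a power of two $M$ with $N^{1/d}H^{-O(L)}\le M\le N^{1/d}/H$ such that, with $h_0=H$, $h_i=(M/H)^{d_i}$ for $i\ge1$, and $b_i=b^{(h_i)}$,
\[
\mathcal M:=\EE_{x\in\ZZ/N\ZZ}\,\EE_{y\in[M]}\,\EE_{z,w\in\ZZ/W\ZZ}\prod_{i=0}^kb_i\big(x+P_i(y),z+P_i(w)\big)\gtrsim\gamma\beta^{k+2}.
\]
\end{lemma}

\begin{proof}
Let $\eta=1/(14k)$, let $M_0$ be the largest power of two with $M_0^d\le N$, and put $M_t=M_0H^{-2t}$. Apply Lemma \ref{Lma_Entropy} to the $k$ martingales $t\mapsto b^{(M_t^{d_i})}$. We obtain $t=O(L)$ such that, with $M=M_t/H$ and $b_i'=b^{(M_t^{d_i})}$,
\[
\|b_i-b_i'\|_1\le\eta\beta\qquad(1\le i\le k).
\]

Fix $y\in[M]$ and $1\le i\le k$, and let $Z=\{b_i<\eta\beta\}$. Then $\EE\,b_i'1_Z\le2\eta\beta$. Let $s_1,s_2$ be consecutive multiples of $h_i$ with $s_1\le P_i(y)<s_2$. If $(x+P_i(y),z)\in Z$, then $(x,z)$ belongs to
\[
Z^*=(Z-(s_1,0))\cup(Z-(s_2,0)).
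\]
Membership in $Z^*$ depends only on $I_{h_i}(x)$ and $z$, so $\EE\,b_01_{Z^*}=\EE\,b_i1_{Z^*}$. Since $|s_j|\lesssim M_t^{d_i}/H$, translating $b_i'$ by $(s_j,0)$ changes it by $O(\beta/H)$ in $L^1$. Hence
\[
\EE\,b_01_{Z^*}\le\eta\beta+\EE\,b_i'1_{Z^*}\le5\eta\beta+O(\beta/H)\le6\eta\beta.
\]

Now define
\[
G_{x,y}=\{z:\ b_i(x+P_i(y),z)\ge\eta\beta\text{ for all }0\le i\le k\}.
\]
We have shown that $\EE_{x,z}\,b_0(x,z)1_{G_{x,y}}(z)\ge\beta-\eta\beta-6k\eta\beta\ge\beta/2$. As $b_0\le2$, the set $G_{x,y}$ has density at least $\beta/8$ for a proportion at least $\beta/8$ of all $x$. Applying (L) to these sets gives $\mathcal M\ge(\beta/8)\,\gamma\,(\eta\beta)^{k+1}$.
\end{proof}

Our assumption on $N$ ensures that $M\ge H^{d+2}$.

\subsection{Proof that (L) implies (G)}
Let $f$ be the $N$-periodic extension of $1_{A^*}$. We claim that
\begin{equation}\label{final}
\Lambda_M(f,\dots,f)\ge\tfrac12\mathcal M-O(R^{-\sigma/2}).
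\end{equation}
Since $\mathcal M\gtrsim R^{-\sigma/4}$, this gives $\Lambda_M(f,\dots,f)\gtrsim R^{-\sigma/4}$. There is no wrap-around, because $A^*\subset[N/4,3N/4)$ and $|P_i(y)|\lesssim N/H$. So $A$ contains $\gtrsim R^{-\sigma/4}NM$ progressions, and (G) follows. It remains to prove \eqref{final}.

Let $\Theta(D)$ be the set of sums $\theta'+\theta''\in\QQ/\ZZ$, where $W\theta'=0$ and $\theta''$ has denominator at most $D$ and coprime to $W$. The set $\Theta(R)$ has at most $WR^2$ elements. By the choice of $T$, it contains every fraction with denominator at most $R$. For a dyadic interval $I\subset[0,N)$ of length at least $H$, put
\[
\widehat f_I(\theta)=\EE_{n\in I}f(n)e(-\theta n),\qquad G_I^D(n)=\sum_{\theta\in\Theta(D)}\widehat f_I(\theta)e(\theta n).
\]
Summing over $\theta'$ first, we find that for any $x\in I$,
\begin{equation}\label{factor}
G^D_I(n)=b^{(|I|)}(x,z)\,\nu_{I,z}^{\le D}(n)\qquad\text{if }n\equiv z\pmod W,
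\end{equation}
where the right side is zero if $\nu_{I,z}$ is undefined.

For $1\le i\le k$, let $g_i$ be the $N$-periodic function that equals $G_I^R$ on each dyadic interval $I\subset[0,N)$ of length $h_i$. By \eqref{factor}, \eqref{moment} and Proposition \ref{Prop_Level},
\begin{equation}\label{gnorm}
\|g_i\|_{k+1}\le\|g_i\|_\ell\le4R^{2\epsilon}.
\end{equation}

\emph{Step 1: replacing $f$ by $g_i$.}
The difference of two elements of $\Theta(R)$ has denominator at most $WR^2$. Hence, for $\theta\in\Theta(R)$ and every dyadic interval $I$ of length $h_i$,
\[
\sum_{n\in I}(f-g_i)(n)e(-\theta n)=O(W^2R^4).
\]
Also $\|f-g_i\|_\infty\le2WR^2$.

Let $\psi$ be a Schwartz function with $\widehat\psi=1$ on $[-1,1]$ and $\widehat\psi=0$ outside $[-2,2]$. Put $X=M^{d_i}/R$ and
\[
K(n)=X^{-1}\psi(n/X)\sum_\theta e(\theta n),
\]
where $\theta$ runs over the fractions in $\QQ/\ZZ$ with denominator at most $R$. These are $R^{-2}$-separated and $X>4R^2$, so $\widehat K=1$ on $\fM_i(R,M)$. Split the convolution $(f-g_i)*K$ into dyadic intervals of length $h_i$, and freeze $\psi$ on each of them. This gives
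\[
\|(f-g_i)*K\|_\infty\lesssim R^2\Big(\frac{W^2R^4}{h_i}+\frac{WR^2h_i}X\Big)\lesssim\frac{W^2R^6}H\le\frac1R.
\]
The function $(f-g_i)-(f-g_i)*K$ has no frequency in $\fM_i(R,M)$. Replace the last $k$ copies of $f$ one at a time, using Corollary \ref{Cor_Weyl}(a), \eqref{gnorm} and H\"older's inequality. We obtain
\begin{equation}\label{replace}
\Lambda_M(f,\dots,f)=\Lambda_M(f,g_1,\dots,g_k)+O(R^{2k\epsilon-\sigma}).
\end{equation}

\emph{Step 2: evaluating the main term.}
Write $I_i=I_{h_i}(x+P_i(y))$ for $0\le i\le k$. Expanding the $g_i$ gives
\[
\Lambda_M(f,g_1,\dots,g_k)=\sum_{\theta\in\Theta(R)^k}\EE_{x\in[0,N)}\EE_{y\in[M]}\,a_\theta(x,y)\,f(x)\,e\Big(x\sum_i\theta_i\Big)\,e\Big(\sum_i\theta_iP_i(y)\Big),
\]
where $a_\theta(x,y)=\prod_{i=1}^k\widehat f_{I_i}(\theta_i)$ is bounded by $1$.

Suppose that $x$ and $y$ are each changed by at most $H$. Then $a_\theta$ is unchanged unless some $x+P_i(y)$ lies within $O(HM^{d_i-1})$ of an endpoint of $I_i$. For fixed $y$, this happens for a proportion $O(H^{d+1}/M)=O(1/H)$ of all $x$.

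The phase $e(\sum_i\theta_iP_i(y))$ has period at most $WR^k\le H$. So we may replace it by its mean, at a cost $O(1/H)$. At the same cost we may replace $f(x)e(x\sum_i\theta_i)$ by its average over $I_0$, which is $\widehat f_{I_0}(-\sum_i\theta_i)$. Since $\sum_i\theta_i\in\Theta(R^k)$, summing over $\theta$ gives
\[
\Lambda_M(f,g_1,\dots,g_k)=\EE_{x,y}\,\Lambda_\infty\big(G_{I_0}^{R^k},G_{I_1}^R,\dots,G_{I_k}^R\big)+O\big((WR^2)^k/H\big).
\]
The error is $O(1/R)$.

The functions $\nu_{I,z}^{\le D}$ have periods coprime to $W$. By \eqref{factor}, the Chinese remainder theorem and Proposition \ref{Prop_Count}, the inner term is equal to
\[
\big(1+O(B^{-\sigma/2})\big)\,\EE_{z,w\in\ZZ/W\ZZ}\prod_{i=0}^kb_i\big(x+P_i(y),z+P_i(w)\big).
\]
As $B$ is large, this and \eqref{replace} prove \eqref{final}. \qed

\section{A $p$-adic Sobolev smoothing inequality}\label{Sec_Local}

In this section $k=2$, and $P_1=P$, $P_2=Q$ satisfy the first hypothesis of Theorem \ref{Thm_Three}. We prove (L). By Theorem \ref{Thm_LocalGlobal}, the upper bound in Theorem \ref{Thm_Three} follows.

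\subsection{Flattening the progression}
Put $a_i=P_i'(0)$, so that $a_0=0$, and let $g=\gcd(a_1,a_2)$. Define
\[
(c_0,c_1,c_2)=\tfrac1g\,(a_1-a_2,\ a_2-a_0,\ a_0-a_1).
\]
These integers have no common factor, and $\sum_ic_i=\sum_ic_ia_i=0$. For $\kappa\in\QQ$, let $\phi(x)=(e^{\kappa x}-1)/\kappa$, with $\phi(x)=x$ if $\kappa=0$.

\begin{lemma}\label{Lma_Flat}
There are $\kappa\in\QQ$, $\kappa'\in\QQ\setminus\{0\}$ and $m\ge2$ such that
\[
\Psi(y):=\sum_{i=0}^2c_i\phi(P_i(y))=\kappa'y^m+O(y^{m+1})
\]
as a power series. Moreover, $m\ge3$ if $c_0c_1c_2\ne0$.
\end{lemma}

\begin{proof}
The constant and linear terms of $\Psi$ vanish. The coefficient of $y^2$ is $\frac12\sum_ic_iP_i''(0)-\frac12\kappa g^2c_0c_1c_2$. If $c_0c_1c_2\ne0$, choose $\kappa$ so that it vanishes. Otherwise take $\kappa=0$.

It remains to see that $\Psi\ne0$. For $\kappa=0$ this is the linear independence of $P$ and $Q$. For $\kappa\ne0$, the identity $\Psi'=0$ would make $e^{\kappa(P-Q)}$ a rational function, which is impossible.
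\end{proof}

Fix a prime $p$, and let $|\cdot|$ be the $p$-adic absolute value. The valuation of a fixed nonzero rational number is bounded independently of $p$. Accordingly, all constants below are uniform in $p$.

We write $\cO(p^j)$ for a power series in the current variables whose coefficients lie in $p^j\ZZ_p$ and tend to zero. Here $j\ge1$ is a constant depending only on $m$, to be chosen in the proof of Proposition \ref{Prop_Smoothing}.

Let $|q|=p^{-t}$ with $t\ge t_0$, where $t_0$ is large in terms of $j,P,Q$. The $n$-th coefficients of $\phi$ and $\Psi$ have valuation at least $-Cn$. Hence
\[
\iota(s):=\frac{\phi(gqs)}{gq}=s+\cO(p^j),
\]
and $\iota$ is an isometric bijection of $\ZZ_p$. On a coset $x^*+gq\ZZ_p$ we use $\iota(s)$ as the coordinate of the point $x^*+gqs$. If $x=x^*+gqs$ and $y=qv$, then $x+P_i(y)$ lies in the same coset, and its coordinate is
\[
u_i=\frac{\phi(gqs+P_i(qv))}{gq}=s+\frac{a_i}g\,v+\cO(p^j).
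\]
The identity $\phi(x+x')=\phi(x)+e^{\kappa x}\phi(x')$ gives
\[
\sum_{i=0}^2c_iu_i=\frac{e^{\kappa gqs}\,\Psi(qv)}{gq}=\frac{\kappa'q^{m-1}}g\big(v^m+\cO(p^j)\big).
\]

At least two of the $c_i$ are $p$-adic units. Permute the three indices, depending on $p$, so that $c_0$ and $c_2$ are units. Then $(a_1-a_0)/g$ is a unit. So $(s,v)\mapsto(u_0,u_1)$ is an element of $\mathrm{GL}_2(\ZZ_p)$ plus $\cO(p^j)$. By the contraction principle it is a measure-preserving bijection of $\ZZ_p^2$, and its inverse has the same form. We arrive at the normal form
\begin{equation}\label{normal}
u_2=\Phi(u_0,u_1)=(1-\theta)u_0+\theta u_1+\delta\big((u_1-u_0)^m+\cO(p^j)\big).
\end{equation}
Here $\theta=-c_1/c_2\in\ZZ_p$, the number $1-\theta$ is a unit, and $|\delta|=|\kappa'q^{m-1}/g|$. If $\theta\ne0$, then $m\ge3$. Enlarging $t_0$, we may assume that $\delta\in p^j\ZZ_p$, and that $\delta\in\theta p^j\ZZ_p$ if $\theta\ne0$.

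\subsection{A sublevel set estimate}

\begin{lemma}\label{Lma_Sublevel}
Let $\Delta_0\in\ZZ[z_1,\dots,z_4]$ be homogeneous of degree $n\ge1$, and let $\mathbf e\in\ZZ^4$ satisfy $|\Delta_0(\mathbf e)|>p^{-j}$. If $\Delta=\Delta_0+\cO(p^j)$, then for every $\tau>0$ the set $\{\mathbf z\in\ZZ_p^4:|\Delta(\mathbf z)|\le\tau\}$ has measure at most $n(p^j\tau)^{1/n}$.
\end{lemma}

\begin{proof}
It suffices to bound the measure on each line $\zeta\mapsto\mathbf z+\zeta\mathbf e$, $\zeta\in\ZZ_p$, and then average over $\mathbf z$. On such a line $\Delta$ is a power series $F(\zeta)$. Its $n$-th coefficient has absolute value larger than $p^{-j}$, and its later coefficients lie in $p^j\ZZ_p$. So for distinct $\zeta_0,\dots,\zeta_n\in\ZZ_p$, the divided difference
\[
\sum_{i=0}^n\frac{F(\zeta_i)}{\prod_{l\ne i}(\zeta_i-\zeta_l)}
\]
has absolute value larger than $p^{-j}$. Thus $\{|F|\le\tau\}$ does not contain $n+1$ points at mutual distances larger than $(p^j\tau)^{1/n}$. It is therefore covered by $n$ balls of that radius.
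\end{proof}

\subsection{The smoothing inequality}
Let $E_n$ denote the average over cosets of $p^n\ZZ_p$. For $|q|=p^{-t}$, put
\[
\Lambda^t(f_0,f_1,f_2)=\iint_{\ZZ_p^2}\prod_{i=0}^2f_i(x+P_i(qv))\,dx\,dv.
\]

\begin{proposition}\label{Prop_Smoothing}
There is $c>0$ such that, for every prime $p$, all integers $t\ge t_0$ and $w\ge0$, and all locally constant $f_0,f_1,f_2$ bounded by $1$,
\[
\big|\Lambda^t(f_0,f_1,f_2)-\Lambda^t(E_{mt+w}f_0,E_{mt+w}f_1,E_{mt+w}f_2)\big|\lesssim2^{-cw}.
\]
\end{proposition}

\begin{proof}
We work on one coset of $gq\ZZ_p$, in the coordinates above. There the counting operator becomes
\[
\mathcal T(f_0,f_1,f_2)=\iint_{\ZZ_p^2}f_0(u_0)f_1(u_1)f_2(\Phi(u_0,u_1))\,du_0\,du_1.
\]
The characters of $\ZZ_p$ are $e(\xi u)$ with $\xi\in\QQ_p/\ZZ_p$. We claim that if $f_2$ has only frequencies with $|\xi|=\Xi$, and $\mu:=\Xi|\delta|\ge1$, then
\begin{equation}\label{single}
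|\mathcal T(f_0,f_1,f_2)|\lesssim p^{C}\mu^{-c}\prod_{i=0}^2\|f_i\|_\infty.
\end{equation}

Let us first deduce the proposition. We may assume that $w$ is large. Cosets of $p^{mt+w}\ZZ_p$ become balls of radius $p^{-mt-w}/|gq|$. So $f_2-E_{mt+w}f_2$ is a sum of martingale differences, each bounded by $2$, whose values of $\mu$ are distinct powers of $p$ exceeding $p^{w-C}$. By \eqref{single}, their total contribution is $O(p^{C'-cw})=O(2^{-cw})$. After replacing $f_2$ by $E_{mt+w}f_2$, we can make the same replacement for $f_0$ and $f_1$ without error, because $\Phi$ is $1$-Lipschitz.

We turn to \eqref{single}, assuming that the functions are bounded by $1$. Let $\lambda$ be the largest power of $p$ with $\mu\lambda^2\le1$. Then $\mu\lambda\ge1$ and $\Xi>1/\lambda$. Partition $\ZZ_p$ into balls of radius $\lambda$. On a product $J_0\times J_1$ of two such balls, $\Phi$ differs from its affine approximation by at most $|\delta|\lambda^2\le1/\Xi$. Since $f_2$ is constant on balls of radius $1/\Xi$, we may replace $\Phi$ by this approximation.

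Expand $f_2$ in characters on the image ball, which also has radius $\lambda$. Frequencies are now classes modulo $\{|\xi|\le1/\lambda\}$, and those that occur still have $|\xi|=\Xi$. Write $\widehat f_{i,J}$ for the normalized Fourier coefficients of $f_i$ on $J$, and put $\varrho=\partial_{u_1}\Phi/\partial_{u_0}\Phi$. The derivative $\partial_{u_0}\Phi$ is a unit, and $|\varrho|\le1$. The Cauchy--Schwarz inequality and Parseval's identity give
\[
\Big|\EE_{u\in J_0\times J_1}f_0(u_0)f_1(u_1)f_2(\Phi(u))\Big|^2\le\sum_{|\xi|=\Xi}|\widehat f_{0,J_0}(\xi)|^2\,|\widehat f_{1,J_1}(\xi\varrho)|^2.
\]
Here $\varrho$ may be evaluated at any point of $J_0\times J_1$, since $\xi\varrho$ varies by at most $\mu\lambda\le1/\lambda$.

For each ball $J$ and each $i\in\{0,1\}$, choose independently a random frequency $\xi_i(J)$ with probabilities $|\widehat f_{i,J}(\xi)|^2$, giving any remaining mass to $0$. Fix representatives in $\QQ_p$, and view $\xi_0,\xi_1$ as functions on $\ZZ_p$. The last inequality shows that $|\mathcal T|^2$ is at most the expected measure of
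\[
\mathcal S=\Big\{(u_0,u_1):\ |\xi_0(u_0)|=\Xi,\quad\Big|\frac{\xi_1(u_1)}{\xi_0(u_0)}-\varrho(u_0,u_1)\Big|\le\frac{|\delta|}{\mu\lambda}\Big\}.
\]
We bound the measure of $\mathcal S$ for arbitrary functions $\xi_0,\xi_1$.

Differentiating \eqref{normal} gives
\[
\varrho=\frac\theta{1-\theta}+\frac\delta{(1-\theta)^2}\big(m(u_1-u_0)^{m-1}+\cO(p^j)\big).
\]
Put $\varrho_*=\theta$ if $\theta\ne0$, and $\varrho_*=\delta$ otherwise. Then $|\varrho|\le|\varrho_*|$ and $|\delta|\le|\varrho_*|$.

By two applications of the Cauchy--Schwarz inequality, the quadruples $(x_1,x_2,x_1',x_2')$ for which all four points $(x_a,x_b')$ lie in $\mathcal S$ have measure at least $|\mathcal S|^4$. For such a quadruple, the matrix $(\xi_1(x_b')/\xi_0(x_a))_{a,b}$ has rank at most one. Therefore
\[
\big|\det\big(\varrho(x_a,x_b')\big)_{a,b}\big|\le\frac{|\varrho_*\delta|}{\mu\lambda}\le p\,\mu^{-1/2}\,|\varrho_*\delta|.
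\]
On the other hand, this determinant is a unit times $\varrho_*\delta\,(\Delta_0+\cO(p^j))$. Writing $D_{ab}=(x_b'-x_a)^{m-1}$, we have
\[
\Delta_0=\begin{cases}m\,(D_{11}+D_{22}-D_{12}-D_{21})&\text{if }\theta\ne0,\\ m^2\,(D_{11}D_{22}-D_{12}D_{21})&\text{if }\theta=0.\end{cases}
\]
In both cases $\Delta_0$ is a nonzero homogeneous polynomial. In the first case this holds precisely because $m\ge3$, which is the purpose of Lemma \ref{Lma_Flat}.

Choose $\mathbf e\in\ZZ^4$ with $\Delta_0(\mathbf e)\ne0$, and let $j$ exceed the valuation of $\Delta_0(\mathbf e)$ at every prime. Lemma \ref{Lma_Sublevel} now gives $|\mathcal S|^4\lesssim p^C\mu^{-c}$. This proves \eqref{single}.
\end{proof}

\subsection{Proof of the upper bound in Theorem \ref{Thm_Three}}
We verify (L). We may assume that $W>1$ and that $G$ has density exactly $\beta$. Let $S$ be the set of primes dividing $W$, put $\pi=\rad(W)$, and lift $G$ to $\ZZ_S$.

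From now on $E_n$ is the average over cosets of $\pi^n\ZZ_S$, and $\Lambda^t$ is defined on $\ZZ_S$ with $q=\pi^t$. Apply Proposition \ref{Prop_Smoothing} at one prime at a time, keeping the other coordinates of $x$ and $v$ fixed. For $t\ge t_0$ we get
\begin{equation}\label{allprimes}
\Lambda^t(1_G,1_G,1_G)=\Lambda^t(b,b,b)+O(|S|\,2^{-cw}),\qquad b=E_{mt+w}1_G.
\end{equation}

Fix a constant $t_1\ge0$ with $p^{t_1}\kappa'\in\ZZ_p$ for all $p$, and assume that $t_0\ge t_1$. The integer $w\ge1$ will be chosen below. As $t$ runs over $t_0+(w+t_1)\NN$, the intervals $[mt-t_1,mt+w]$ are disjoint. By Lemma \ref{Lma_Entropy}, there is such a $t\lesssim w\cL(\beta)$ with
\[
\|b-b'\|_1\le\beta/32,\qquad b'=E_{mt-t_1}1_G.
\]

Let $G'$ be the union of those cosets of $\pi^{mt-t_1}\ZZ_S$ on which $b'\ge\beta/2$, and on which $b\ge b'/2$ holds on at least three quarters of the coset. The cosets failing the first condition contribute at most $\beta/2$ to $\int b'$. Those failing the second contribute at most $8\|b-b'\|_1\le\beta/4$. Hence $G'$ has measure at least $\beta/4$.

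Suppose that the three points $x+P_i(qv)$ lie in $G'$. Translate $x$ by a random element of $\pi^{mt-t_1}\ZZ_S$. Each point is then uniform in its coset, so with probability at least $1/4$ we have $b\ge\beta/4$ at all three points. Thus
\[
\Lambda^t(b,b,b)\ge\tfrac14(\beta/4)^3\,\Lambda^t(1_{G'},1_{G'},1_{G'}).
\]

To bound the last count, pass to a coset of $gq\ZZ_S$ and use the coordinate $\iota$ at each prime. The set $G'$ is invariant under $\kappa'q^m\ZZ_S$. So in these coordinates it is invariant under $\delta\ZZ_p$ at each $p\in S$, and the last term in \eqref{normal} can be dropped. What remains is exactly the law of the linear pattern $(s+a_iv/g)_{i=0,1,2}$, with $s,v$ uniform in $\ZZ_S$.

The set $G'$ has density at least $\beta/8$ on a proportion at least $\beta/8$ of the cosets of $gq\ZZ_S$. Lemma \ref{Lma_Linear} therefore gives $\Lambda^t(b,b,b)\ge\exp(-\cL(\beta)^C)$.

Finally, choose $w\lesssim\cL(\beta)^C+\log(2|S|)$ so that the error in \eqref{allprimes} is at most half of this bound. The average in (L) is at least
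\[
\pi^{-t}\Lambda^t(1_G,1_G,1_G)\ge\tfrac12\,\pi^{-t}\exp(-\cL(\beta)^C)\ge\exp\big(-\cL(\beta/\pi)^{C'}\big).
\]
This proves (L). \qed

\section{Proof of Theorem \ref{Thm_Lower}}\label{Sec_Lower}

The polynomials $P_i(y)/y$ have no common factor in $\QQ[y]$, so some combination of them with coefficients in $\ZZ[y]$ is a nonzero integer. Fix a prime $p$ not dividing this integer. If $p$ divides every $P_i(y)$, then $p$ divides $y$. Also, $p$ does not divide $g=\gcd(P_1'(0),\dots,P_k'(0))$.

In this section put $a_i=P_i'(0)/g$. Let $\varrho(n)$ be the largest density of a subset of $[n]$ with no pattern $x,x+a_1y,\dots,x+a_ky$ with $y\ne0$.

Put $Q_j=p^{2^j}$, and let $J$ be the largest integer with $Q_J\le N$. For $0\le j\le J$, let $n_j=\lceil Q_j/(2\max_i|a_i|)\rceil$. Choose $B_j\subset[0,n_j)$ of density $\varrho(n_j)$ with no such pattern. Define
\[
A_\infty=\big\{x\in p\ZZ:\ \lfloor x/Q_j\rfloor\bmod Q_j\in B_j\ \text{ for all }0\le j\le J\big\}.
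\]
The conditions involve disjoint blocks of base-$p$ digits. So $A_\infty$ is periodic, with density $p^{-1}\prod_j|B_j|/Q_j$.

We claim that $A_\infty$ contains no progression \eqref{pattern} with $y\ne0$ and diameter less than $N$. Suppose that it does. Then $p\mid y$. Some $P_i(y)$ is a nonzero multiple of $y$, so $|y|<N$. Hence there is $j\le J$ such that $Q_j$ divides $y$ but $Q_j^2$ does not.

We have $P_i(y)\equiv ga_iy\pmod{Q_j^2}$. Let $u_i\in B_j$ be the $j$-th block of digits of $x+P_i(y)$. Then
\[
u_i-u_0\equiv a_iy'\pmod{Q_j},\qquad y'=gy/Q_j\not\equiv0\pmod{Q_j}.
\]
The integers $a_l(u_i-u_0)-a_i(u_l-u_0)$ are multiples of $Q_j$. They are smaller than $Q_j$ in absolute value, so they vanish. Since the $a_i$ have no common factor, $u_i-u_0=a_iy''$ for an integer $y''$ with $y''\equiv y'\pmod{Q_j}$. In particular $y''\ne0$, which contradicts the choice of $B_j$.

Intersecting a suitable translate of $A_\infty$ with $[N]$, we conclude that
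\begin{equation}\label{product}
\frac{r_\cP(N)}N\ge\frac1p\prod_{j=0}^Jc\,\varrho(n_j).
\end{equation}

For (a), the pattern contains three distinct points, one of which is a fixed rational convex combination of the other two. Behrend's construction \cite{Beh} avoids any such equation, and gives $\varrho(n)\gtrsim\exp(-C\sqrt{\log n})$. Since $\sum_{j\le J}2^{j/2}\lesssim\sqrt{\log N}$, part (a) follows from \eqref{product}. This also proves the lower bound in Theorem \ref{Thm_Three}.

For (b), we have $\varrho(n)=r_{k+1}(n)/n$. Covering $[N]$ by intervals of length $n$ shows that $\varrho(n)\ge\varrho(N)/2$ for $n\le N$. Since $J\lesssim\log\log N$, part (b) follows from \eqref{product} as well. \qed

\begin{thebibliography}{KMPWW}

\bibitem[Beh]{Beh} F.~A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. 32 (1946), 331--332.

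\bibitem[BL]{BL} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.

\bibitem[Bou]{Bou} J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive density in the real line}, J. Analyse Math. 50 (1988), 169--181.

\bibitem[Chr]{Chr} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

\bibitem[GS]{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

\bibitem[Hon]{Hong} G.-D. Hong, \emph{Polynomial Szemer\'edi for sets with large Hausdorff dimension on the Torus}, arXiv preprint, July 2025.

\bibitem[JLLOS]{JLLOS} M. Jaber, Y.~P. Liu, S. Lovett, A. Ostuni and M. Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, arXiv:2504.07006.

\bibitem[JMR]{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Trilinear compensated compactness and nonlinear geometric optics}, Ann. of Math. 142 (1995), 121--169.

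\bibitem[KLLM]{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer, \emph{Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math. Soc. 37 (2024), 245--279.

\bibitem[KLM]{KLM} N. Keller, N. Lifshitz and O. Marcus, \emph{Sharp hypercontractivity for global functions}, arXiv preprint, 2023.

\bibitem[KM]{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proceedings of FOCS 2023.

\bibitem[KMPWW]{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

\bibitem[KMTT]{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for sets lacking polynomial progressions with shifted prime difference}, arXiv:2608.19525.

\bibitem[OAI1]{OAI1} OpenAI, \emph{A power saving for square-difference-free sets}, preprint, 2026, github.com/openai/math.

\bibitem[OAI2]{OAI2} OpenAI, \emph{A power saving for intersective polynomial differences with an exponent depending only on the degree}, preprint, 2026, github.com/openai/math.

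\bibitem[OAI3]{OAI3} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026, github.com/openai/math.

\bibitem[Pel19]{P19} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019), 749--774.

\bibitem[Pel20]{P20} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020), e16.

\bibitem[PP]{PP} S. Peluse and S. Prendiville, \emph{A polylogarithmic bound in the nonlinear Roth theorem}, Int. Math. Res. Not. IMRN (2022), 5658--5684.

\bibitem[Ruz]{Ruz} I.~Z. Ruzsa, \emph{Difference sets without squares}, Period. Math. Hungar. 15 (1984), 205--209.

\bibitem[SW]{SW} X. Shao and M. Wang, \emph{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, arXiv preprint, 2025.

\bibitem[Tao]{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016), e8.

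\bibitem[You]{You} K. Younis, \emph{Lower bounds in the polynomial Szemer\'edi theorem}, arXiv:1908.06058.

\bibitem[Zha]{Zhao} Y. Zhao, \emph{On the quantitative bounds of nonlinear Roth theorem}, arXiv:2610.13204.

\end{thebibliography}

\end{document}
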